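\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\gep}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\ord}{ord}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Small time local attainability of a point in dimension three:\\ a necessary and sufficient condition\\ for systems with any number of inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize small time local controllability at an equilibrium, with arbitrarily small controls, for all real analytic control affine systems in $\R^3$. The number of inputs is arbitrary. For each critical direction, either three Puiseux arcs produce an explicit control variation of finite order, or a Lipschitz solution of a Hamilton-Jacobi inequality shows that the direction cannot be attained. Consequently, continuity of the minimum time function for all control bounds implies its H\"older continuity, and controllability is shared by all systems with the same Taylor polynomial of a suitable order. For this notion of controllability, this answers two questions of Agrachev in dimension three. Neither analyticity nor the affine structure can be dropped.
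\end{abstract}

\noindent\emph{2020 Mathematics Subject Classification:} Primary 93B05; Secondary 49L20, 35F21, 32B20.

\noindent\emph{Keywords:} small time local controllability, minimum time function, H\"older regularity, finite determinacy, subanalytic functions.

\section{Introduction}

The object of this paper is the control affine system
\begin{equation}\label{eqsys}
\dot q=f_0(q)+\sum_{j=1}^m u_jf_j(q),\qquad q\in\R^3,
\end{equation}
where the vector fields are real analytic near the origin and $f_0(0)=0$. For $\gep>0$, let $T_\gep(q)$ be the minimum time needed to steer $q$ to the origin with measurable controls satisfying $|u|\le\gep$. The origin is \emph{small time locally attainable} (STLA) if $T_\gep$ is continuous at $0$ for every $\gep>0$. The system is \emph{small time locally controllable} (STLC) if, for all $t,\gep>0$, the points reachable from $0$ within time $t$ by such controls fill a neighborhood of $0$. This is the usual notion with small controls, see \cite{cor,mar}.

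Sufficient conditions for these properties, such as the positive basis condition on higher order Hamiltonians of Soravia \cite{so}, normally deliver more than continuity. They give an estimate
\begin{equation}\label{eqhol}
T_\gep(q)\le C|q|^\theta\qquad\hbox{near }0,
\end{equation}
and they involve only finitely many derivatives of the data. Agrachev \cite{ag} asked whether these two features belong to controllability itself. Does every controllable analytic system satisfy (\ref{eqhol})? Is its controllability shared by all systems with the same Taylor polynomial of some order? In the plane both answers are positive, by work of Petrov \cite{pe}. Jafarpour \cite{ja} proved that the first property implies the second, and lists both questions as open from dimension three on.

We give a necessary and sufficient condition for (\ref{eqsys}) to be STLC, and deduce that both answers are positive (Theorem \ref{teomain}). More precisely, if (\ref{eqsys}) is STLC, then there is $\theta>0$ such that every $q$ near $0$ can be steered to $0$, and reached from $0$, in time $|q|^\theta$ with controls bounded by $|q|^\theta$. This remains true after any Lipschitz perturbation of the fields that vanishes to a sufficiently high order.

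The idea is as follows. In suitable coordinates $(x,y,z)$, the variable $x$ is directly controlled, $y$ is controlled through $x$ and the other inputs, and only the two $z$-directions are in doubt. To lower $z$, we leave the origin along one Puiseux arc, collect a gain along a second one, and return along a third. This works if the gain dominates both the cost of the round trip and the cost of crossing between the arcs. Our main task is to show that nothing else can work. When no such triple of arcs exists, we construct a surface $z=W(t,x,y)$ that trajectories cannot cross. We correct an approximate surface term by term, and split the domain whenever crossing it becomes too expensive.

The presence of several inputs is the source of the main difficulty. The system may then have curves of equilibria that can be travelled quickly in both directions. Controllability is no longer decided at an order bounded in terms of the rank condition, the corrections need not stop, and an error of any finite order would spoil the construction (Example \ref{exasmooth}). We prove that in this case the corrections converge. This is where analyticity is essential.

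The literature on (\ref{eqsys}) mostly provides Lie bracket conditions, valid in every dimension, that are either sufficient or necessary. We recall the sufficient conditions of Sussmann \cite{su1,su2} and of Agrachev and Gamkrelidze \cite{agg}, and the necessary conditions of Sussmann \cite{su1} and Stefani \cite{ste}. Recent progress on both sides is due to Beauchard and Marbach \cite{bm1,bm2,bm3} and is surveyed in \cite{mar}. For obstructions with several inputs see also Giraldi, Lissy, Moreau and Pomet \cite{glmp} and Gherdaoui \cite{gh}. Kawski \cite{ka} showed that in dimension four one may need variations with an unbounded number of switchings. Some of our tools are classical. Treating a directly controlled coordinate as an input is Goh's transformation, and Newton diagrams were brought to local controllability by Agrachev \cite{ag2}. Our corrections follow the Newton polygon method for differential equations, see e.g. \cite{gs}.

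We assume controllability for every bound on the controls. Agrachev's questions can also be asked for one fixed control set. For a general compact convex set, (\ref{eqhol}) then fails even in $\R^3$ (Example \ref{exanonaff}). We do not settle the case of a fixed polytope, which is the original formulation in \cite{ag}, and we make no claim in higher dimension.

Section 2 contains the normal form and the facts we need on subanalytic functions. Section 3 introduces the condition and proves that it is sufficient. Section 4 proves that it is necessary and ends with the main theorem. Section 5 is devoted to examples, and the Appendix to the convergence lemma.

\section{Preliminaries and notations: variations and a normal form}

The letter $C$ denotes positive constants that may change from line to line. We write $f\asymp g$ if $f/g$ lies between two positive constants, and $f^\pm=\max(\pm f,0)$.

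\subsection{Variations}

A vector $e$ is a \emph{variation} if there is $\theta>0$ such that, for every small $\delta>0$, some control with duration and sup norm at most $\delta^\theta$ steers $0$ to $\delta e+o(\delta)$. We consider the property
\begin{itemize}
\item[$(P_\theta)$] every $q$ near $0$ can be steered to $0$, and can be reached from $0$, in time at most $|q|^\theta$ with controls bounded by $|q|^\theta$.
\end{itemize}
The next lemma is a version of the classical positive basis argument, compare \cite{fr,ja,so}.

\begin{lem}\label{lemvar}
Suppose that $\pm e_1,\pm e_2,\pm e_3$ are variations of (\ref{eqsys}), for some basis of $\R^3$. Then there are $N$ and $\theta>0$ such that $(P_\theta)$ holds for every system with locally Lipschitz fields $g_j=f_j+O(|q|^N)$, $0\le j\le m$.
\end{lem}
\begin{proof}
Declare the basis orthonormal. Let $\theta$ work for the six variations, and take $N\ge1/\theta$. Given $q$, let $\delta=|q|/\sqrt3$ and choose one of the six vectors with $e\cdot q\le-\delta$. The corresponding trajectory of (\ref{eqsys}) stays within $C\delta^\theta$ of $0$. By Gronwall's inequality, the same control steers $q$, in the perturbed system, to
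$$q+\delta e+o(\delta)+O\big(\delta^\theta(|q|+\delta^{N\theta})\big).$$
This point has norm at most $0.9|q|$ if $q$ is small. Iterating, we reach $0$ in time $C|q|^\theta$, and a smaller $\theta$ absorbs the constants.

For the time reversed system, the reversed control steers $\delta e+o(\delta)$ to $0$, hence $0$ to $-\delta e+o(\delta)$. So that system satisfies the same hypothesis, which gives the other half of $(P_\theta)$.
\end{proof}

\subsection{The normal form}

We shall meet four situations (D1)--(D4) in which the system is not STLC. In each of them we call it \emph{degenerate}. The first is (D1): all the $f_j$ vanish at $0$.

Otherwise we may assume $f_1=\partial_x$ in coordinates $(x,w)\in\R\times\R^2$. Take $u=\dot x$ and $v=(u_2,\dots,u_m)$ as controls. With $J=\{0,2,\dots,m\}$, $v_0=1$ and $|v|=\sum_{j\ge2}|v_j|$, the system becomes
$$\dot x=u,\qquad \dot w=\sum_{j\in J}v_jF_j(x,w).$$
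Since $f_0(0)=0$, this feedback affects neither the STLC property nor the variations.

Let $k$ be the least order of vanishing at $x=0$ of the maps $F_j(x,0)$. If (D2) $k=\infty$, the $x$-axis is invariant. Otherwise we distinguish two cases.
\begin{itemize}
\item[] \emph{Case I}: $F_0(x,0)$ has order $k$. We put $j_*=0$.
\item[] \emph{Case II}: $F_0(x,0)$ has order larger than $k$. We relabel the controls so that $F_2(x,0)$ has order $k$, and put $j_*=2$.
\end{itemize}
Choose coordinates $w=(y,z)$ in which the planar field $\partial_x^kF_{j_*}(0,w)/k!$ is $\partial_y$, and write $F_j=(a_j,b_j)$. Then
\begin{equation}\label{eqnf}
\dot x=u,\qquad \dot y=a:=\sum_{j\in J}v_ja_j,\qquad \dot z=b:=\sum_{j\in J}v_jb_j,
\end{equation}
\begin{equation}\label{eqrough}
a_j=\lambda_jx^k+O(|x|^{k+1}+|w|),\qquad b_j=O(|x|^k+|w|).
\end{equation}
Here $\lambda_{j_*}=1$, and the expansion of $b_{j_*}$ in powers of $x$ has no term in $x^k$. In Case II we have $\lambda_0=0$, and a linear change of $v$ makes $\lambda_j=0$ for $j\ge3$.

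Situation (D3) is Case I with $k$ even, which is Stefani's obstruction \cite{ste}. Put $I(t)=\int_0^tx^k$. For small times and controls, Gronwall's inequality gives $|w|\le CI$, and then $y\ge I/2-CtI\ge0$. If (D4) all the $b_j(x,y,0)$ vanish identically, the plane $z=0$ is invariant.

From now on the system is nondegenerate. Give weights $1$ and $k+1$ to $x$ and $y$, and let $\rho=(x^{2k+2}+y^2)^{1/(2k+2)}$. Let $d\ge k$ be the least weighted order of the functions $b_j(x,y,0)$, and let $P_j(x,y)$ be their parts of weight $d$. The $P_j$ are not all zero, and
\begin{equation}\label{eqlead}
a_j=\lambda_jx^k+O(\rho^{k+1}),\qquad b_j=P_j+O(\rho^{d+1})\qquad\hbox{when }z=O(\rho^{d+1}).
\end{equation}

In Case II with $P_0\not\equiv0$ we make one more change. Here $d\ge k+1$. For a constant $\sigma$, substitute $v_2+\sigma u$ for $v_2$, and straighten the field $\partial_x+\sigma F_2$ that now multiplies $u$, keeping the plane $x=0$ fixed. If $z$ has weight $d+1$, the new coordinates are $x$, $y-\sigma x^{k+1}/(k+1)$ and $z$, up to terms of weight at least $k+2$ in the second and at least $d+1$ in the third. Hence (\ref{eqrough}) and (\ref{eqlead}) persist with the same $k,d,\lambda_j$, while $P_0$ becomes $P_0(x,y+\sigma x^{k+1}/(k+1))$. We choose $\sigma$ so that the new $P_0(1,0)$ is not zero.

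We have thus arranged that
\begin{equation}\label{eqalt}
\begin{array}{l}
\hbox{either $P_{j_*}$ contains no monomial $x^ky^l$, and $P_0\equiv0$ if we are in Case II,}\\
\hbox{or we are in Case II, $d\ge k+1$ and $P_0(1,0)\ne0$.}
\end{array}
\end{equation}
In both alternatives $b_{j_*}(x,0,0)=O(x^{k+1})$.

This normal form is preserved by $z\mapsto-z$. It is also preserved by the \emph{reflection} that changes the signs of $(x,y,u)$ in Case I, and of $(y,v)$ in Case II. We therefore give definitions and proofs on the side $y>0$, and transfer them to $y<0$ by reflection.

\begin{lem}\label{lemxy}
The vectors $\pm e_x$ and $\pm e_y$ are variations.
\end{lem}
\begin{proof}
The control $u=\pm h$, $v=0$, used for a time $h$, leads to $\pm h^2e_x+O(h^3)$. Next let $x$ go from $0$ to $\pm h$ and back with speed $h^{1/2}$. In Case I, with $v=0$, the end point is $\pm\frac2{k+1}h^{k+1/2}(e_y+o(1))$, because $k$ is odd. In Case II, with height $+h$, $v_2=\pm h^{1/2}$ and the other controls $v_j$ zero, it is $\pm\frac2{k+1}h^{k+1}(e_y+o(1))$.
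\end{proof}

\subsection{Subanalytic functions}

Subanalytic means globally subanalytic, and analytic functions are restricted to compact neighborhoods of the origin. A \emph{Puiseux series} is a convergent Laurent series in some $y^{1/n}$, $y>0$. Its least exponent is denoted by $\ord$, with $\ord0=\infty$. We use three known facts.
\begin{itemize}
\item[(S1)] Subanalytic sets are stable under Boolean operations, closure and projection, so a maximum over a compact subanalytic family is subanalytic. A subanalytic function of one small variable $y>0$ is a Puiseux series. Every point in the closure of a subanalytic set is the limit of a subanalytic curve in the set (curve selection). See \cite{dm}.
\item[(S2)] If $\phi(y,\gep)$ is subanalytic, there are integers $n,\nu$ and $\gep_0>0$ such that $\tau^\nu\phi(\tau^n,\gep)$ extends analytically to a neighborhood of $\{0\}\times(0,\gep_0)$. The order of $\phi(\cdot,\gep)$ is the same for all small $\gep$. See \cite{paw}.
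\item[(S3)] If $\phi(\omega,p)$ is subanalytic on $\R^l\times\R$, there is a finite cylindrical decomposition into subanalytic cells with the following property. On each cell that is a band in the $p$-direction,
$$\phi=A(\omega)\,|p-\pi(\omega)|^r\,U(\psi(\omega,p)),\qquad p\ne\pi(\omega).$$
Here $\psi$ is a bounded map with components of the form $B(\omega)|p-\pi(\omega)|^{r'}$, the exponents are rational, $A,B,\pi$ are subanalytic, and $U$ is analytic and positive near the closure of the range of $\psi$. This is the preparation theorem \cite{par,lr}.
\end{itemize}
In (S3), the functions $\pi$ and the functions whose graphs bound the bands, all extended by zero, are called the \emph{centers} of $\phi$ in the variable $p$. There are finitely many of them.

\section{Small time local attainability along arcs}

Put $\alpha_0=1/(k+1)$ and $\kappa_0=(d+1)\alpha_0\ge1$. Throughout, $y>0$ is small, $|x|\le Cy^{\alpha_0}$ and $|v|\le1$.

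A \emph{profile} is a Puiseux series $S=O(y)$. Given a profile, we evaluate $a_j,b_j$ at $z=S(y)$ and define
$$c_j=b_j-S'a_j,\qquad c=\sum_{j\in J}v_jc_j,\qquad \omega=1+\frac{|a|}y,\qquad \hat c=\frac c\omega .$$
Thus $c$ is the rate at which the system rises above the surface $z=S(y)$. The normalized cost $\hat c$ measures the rise accumulated until either a unit of time has passed or $y$ has changed by a fixed factor. By (\ref{eqrough}),
\begin{equation}\label{eqsize}
a_j,c_j=O(y^{k\alpha_0}),\qquad\omega=O(y^{-\alpha_0}),\qquad\hbox{and in Case II }\ a=O(|v|y^{k\alpha_0}+y).
\end{equation}
If $S$ is replaced by a profile $S+D$ with $D=O(y^\gamma)$, $\gamma\ge1$, then
\begin{equation}\label{eqchange}
c_j\ \hbox{ becomes }\ c_j-D'a_j+O(y^\gamma),\qquad \omega\ \hbox{ becomes }\ \omega+O(y^{\gamma-1}).
\end{equation}
In particular $\omega$ changes by a bounded factor, and $c$ changes by $O(y^\gamma\omega)$.

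An \emph{arc} $A=(\zeta,v)$ consists of Puiseux series $x=\zeta(y)$ and $v=v(y)$ with $v\to0$, where $\zeta=o(y^{\alpha_0})$ in Case I and $\zeta=O(y^{\alpha_0})$ in Case II. It is \emph{forward} if $a/y\to+\infty$ along it, and \emph{backward} if $a/y\to-\infty$. These notions do not depend on the profile.

Given two or three arcs, let $I(y)$ be the smallest interval containing their values $\zeta(y)$, and let $\ell(y)$ be its length. Their \emph{crossing cost} is
$$\Gamma(y)=\ell(y)\max_{x\in I(y)}|c_0(x,y)|.$$
In both cases (\ref{eqsize}) gives, uniformly in $x$ and $v$,
\begin{equation}\label{eqtrack}
|\zeta'a|\le C|v|+o(1),\qquad \ell\,|a_0|/y=o(1).
\end{equation}

\begin{defin}\label{deftriple}
A \emph{descending triple} consists of a profile, a forward arc $A_+$, a backward arc $A_-$ and an arc $A_0$, on either side of the plane $y=0$, such that $\hat c(A_0)<0$ and
$$\hat c(A_+)^++\hat c(A_-)^++\Gamma=o\big(|\hat c(A_0)|\big)\qquad\hbox{as }y\to0.$$
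An \emph{ascending triple} is a descending triple of the system obtained by $z\mapsto-z$.
\end{defin}

The arc $A_0$ may coincide with one of the other two. The following criterion is often convenient.

\begin{lem}\label{lempair}
Let $A_+$ be forward and $A_-$ backward, and let $\gamma\ge1$ be rational. Suppose that $y^{-\gamma}\hat c(A_\pm)\to\nu_\pm\in\R$, that $\nu_++\nu_-<0$, and that $\Gamma=o(y^\gamma)$. Then there is a descending triple.
\end{lem}
\begin{proof}
Add $\nu_+y^\gamma/\gamma$ to the profile. By (\ref{eqchange}) the two limits become $0$ and $\nu_++\nu_-$. By (\ref{eqtrack}) we still have $\Gamma=o(y^\gamma)$. Take $A_0=A_-$.
\end{proof}

\begin{prop}\label{propsuff}
If there is a descending triple, then $-e_z$ is a variation.
\end{prop}
\begin{proof}
Write $\hat c(A_0)\asymp-y^\gamma$, where $\gamma\ge0$ because $c$ is bounded. By (S1) and (\ref{eqtrack}) there is $\eta\in(0,\alpha_0]$ such that
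$$\hat c(A_\pm)^++\Gamma=O(y^{\gamma+\eta}),\qquad y/|a(A_\pm)|=O(y^\eta),$$
and such that $v$ and $\zeta'a$ along the arcs, as well as $\zeta'a_0$ and $\ell a_0/y$ on $I$, are $O(y^\eta)$. Put $\theta=\eta/3$. For small $r>0$ we build a closed curve $(x(t),y(t))$ in five stages, always with $\dot y=a(x,y,S(y),v)$ and $u=\dot x$.

1. Follow $A_+$ from $y=0$ to $y=r$. This takes a time $\int_0^rdy/a=O(r^\eta)$, and
$$\int c^+dt\le2\int_0^r\hat c(A_+)^+\frac{dy}y=O(r^{\gamma+\eta}).$$

2. Cross to $A_0$. Take $v=0$ and $x=(1-s)\zeta_+(y)+s\zeta_0(y)$, where $s$ grows from $0$ to $1$ with speed $r^\theta/\ell(r)$. The stage is void if $\ell\equiv0$. It lasts $\ell(r)r^{-\theta}=O(r^{2\theta})$ and changes $y$ by $O(r^{1+2\theta})$. Moreover $u=O(r^\theta)$ and $\int|c|\,dt=O(r^{\gamma+2\theta})$.

3. Follow $A_0$ for a time $r^\theta/\omega(A_0)(r)$. Since $|\dot y|\le y\omega$, we keep $y=r(1+O(r^\theta))$. Hence $c<0$ and $\int c\,dt\asymp-r^{\gamma+\theta}$.

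4. Cross to $A_-$ as in stage 2.

5. Follow $A_-$ down to $y=0$, with the estimates of stage 1.

The total duration and the controls are $O(r^\theta)$. The function $G(r)=-\int c\,dt$ is continuous and tends to $0$ with $r$. Since $\int c^+dt=O(r^{\gamma+2\theta})$, we have
$$G(r)\ge r^{\gamma+\theta}/C,\qquad \int|c|\,dt\le2G(r).$$
The closed curve $(x,y,S(y))$ solves (\ref{eqnf}) except for the defect $c$ in the last equation. By Gronwall's inequality, the true trajectory from $0$ with the same controls ends at $-G(r)(e_z+O(r^\theta))$. Every small $\delta>0$ equals $G(r)$ for some small $r$, and then $r\le C\delta^{1/(\gamma+\theta)}$.
\end{proof}

\section{Necessity of the condition: construction of barriers}

For a function $W(t,x,y)$ we consider the Hamiltonian expression
$$\cH W=b-W_t-uW_x-aW_y,\qquad\hbox{with $a,b$ evaluated at }z=W.$$
For a profile, $\cH S=c$. We call $W$ a \emph{barrier} on a planar set $E$ if, for some $t_0,r_0,\gep_0>0$:
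\begin{itemize}
\item $W$ is $C^1$ with bounded first derivatives on $[0,t_0]\times(E\cap\{0<\rho<r_0\})$, and tends to $0$ uniformly as $\rho\to0$;
\item $\cH W\ge0$ on this set whenever $|u|+|v|\le\gep_0$.
\end{itemize}
Barriers on finitely many sets can be given the same constants $t_0,r_0,\gep_0$.

\emph{In Sections 4.1 and 4.2 we assume that there is no descending triple.} Below, $\varphi$ is a smooth cutoff with values in $[0,1]$, equal to $1$ on $[-\delta/2,\delta/2]$ and supported in $[-3\delta/4,3\delta/4]$.

\subsection{The case of a horn}

A \emph{horn} is a set $H=\{|x-\xi(y)|\le\delta y^\alpha\}$, where $(\xi,0)$ is an arc and $\alpha>\alpha_0$ is rational. Put $X=(x-\xi)/y^\alpha$. For any profile, $c_j$ is a convergent series in a fractional power of $y$ whose coefficients are polynomials in $X$. We say that $S$ is \emph{adapted} to $H$, with \emph{multiplicity} $i\ge0$, if the following conditions hold.
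\begin{itemize}
\item[(H1)] $c_j=y^\beta(E_j(X)+o(1))$ for some $\beta$ and some polynomials $E_j$. Here $E_0$ vanishes to order exactly $i$ at $0$, is positive for $0<|X|\le\delta$, and $|E_j|\le CE_0$ for $|X|\le\delta$.
\item[(H2)] $\hat c\ge-Cy^\kappa$ on $H$ for small $y$ and $v$, where $\kappa=\beta+\alpha$.
\end{itemize}
By (\ref{eqsize}), $\beta\ge k\alpha_0$, so $\kappa>1$. Condition (H2) says that the possible gain does not exceed the order of the cost of crossing $H$.

\begin{prop}\label{prophorn}
If $S$ is adapted to $H$, there is a barrier $W=S+O(y^\kappa)$ on $H$ that equals $S$ for $|X|\ge3\delta/4$.
\end{prop}
\begin{proof}
We use induction on $i$. If $i=0$, then $c>0$ on $H$ for small $v$, and we take $W=S$. Let $i>0$. In Steps 1--3 we find a barrier $\tilde W=S+O(y^\kappa)$ on $H$, and in Step 4 we cut it off.

\medskip\noindent\emph{Step 1: correcting the profile.}
For a profile $\tilde S=S+O(y^\kappa)$, let $\gamma(\tilde S)$ be the order in $y$, for small $\gep$, of the subanalytic function
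$$\max\{\hat c^{\,-}:\ (x,y)\in H,\ |v|\le\gep\}.$$
It is well defined by (S2), and $\gamma(\tilde S)\ge\kappa$ by (H2) and (\ref{eqchange}). We construct profiles $S_l$, starting from $S_0=S$. If $\gamma_l:=\gamma(S_l)=\infty$, then $\tilde W=S_l$ is a barrier and we stop.

Let $\gamma=\gamma_l<\infty$, and compute the costs with $S_l$. Put $s=a/(y\omega)$, so that $1-|s|=1/\omega$. Consider the limit points of $(s,y^{-\gamma}\hat c)$ as $y\to0$ and $v\to0$ with $(x,y)\in H$. They form a closed subset of $[-1,1]\times[-C,\infty)$. Let $\nu_\pm\in(-\infty,+\infty]$ be the least second coordinate of a limit point with $s=\pm1$, with $\nu_\pm=+\infty$ if there is none.

Suppose first that $\nu_++\nu_->0$. Choose $\mu$ with $-\nu_-<\gamma\mu<\nu_+$ and set
$$\tilde W=S_l+(\mu-Mt)y^\gamma .$$
If $Mt\le1$, then, with $C$ independent of $M$,
$$\frac{\cH\tilde W}{y^\gamma\omega}\ge\big(y^{-\gamma}\hat c-\gamma\mu s\big)+(M-C)(1-|s|)-\gamma Mt .$$
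For small $y$ and $v$ the first bracket is bounded below. It exceeds a positive constant if $1-|s|$ is also small. Taking $M$ large and then $t_0$ small, we obtain a barrier, and we stop.

Suppose now that $\nu_++\nu_-\le0$. Both numbers are finite. By curve selection they are limits along a forward arc $A_+$ and a backward arc $A_-$ in $H$. Set
$$S_{l+1}=S_l+\mu_ly^{\gamma_l},\qquad\mu_l=\nu_+/\gamma_l .$$
By (\ref{eqchange}) we have $\gamma_{l+1}\ge\gamma_l$ and, for the new profile,
\begin{equation}\label{eqtight}
\hat c(A_\pm)^+=o(y^{\gamma_l}).
\end{equation}
If $\gamma_{l+1}>\gamma_l$, which forces $\mu_l\ne0$, we repeat the construction. If $\gamma_{l+1}=\gamma_l$, we say that the process \emph{stalls}.

\medskip\noindent\emph{Step 2: the process goes on forever.}
Consider the subanalytic function
$$\Phi(y,z,\gep,p)=\max\Big\{\frac{(pa-b)^+}{1+|a|/y}:\ (x,y)\in H,\ |v|\le\gep\Big\},$$
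where $a,b$ are evaluated at $(x,y,z,v)$. Let $\pi_h(y,z,\gep)$ be its centers in the variable $p$. We claim that for each $l$ there is $h$ such that
\begin{equation}\label{eqcenter}
\ord\big(S_l'-\pi_h(y,S_l,\gep)\big)=\gamma_l-1\qquad\hbox{for all small }\gep .
\end{equation}
These orders are constant for small $\gep$, so it suffices to fix one small $\gep$. Put $\gamma=\gamma_l$ and
$$\psi(\mu)=\lim_{y\to0}y^{-\gamma}\Phi(y,S_l,\gep,S_l'+\mu y^{\gamma-1})=\lim_{y\to0}\max\,(\mu s-y^{-\gamma}\hat c)^+ .$$
This function is finite and Lipschitz. The definition of $\gamma_l$ gives $\psi(0)>0$, and the arc $A_+$ gives $\psi(\mu)\ge\mu-\nu_+$.

Suppose that the claim fails. For each center, $S_l'+\mu y^{\gamma-1}-\pi_h$ is then asymptotic either to $S_l'-\pi_h$ for all $\mu>0$, or to $\mu y^{\gamma-1}$ for all $\mu>0$. So all these slopes lie in the same band of (S3) for small $y$, and $\psi(\mu)\asymp\mu^r$ on $(0,\infty)$ for some $r$. Since $0<\psi(0)<\infty$, we get $r=0$. But $\psi$ is unbounded. This proves the claim.

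By (\ref{eqcenter}) and Lemma \ref{lemconv} in the Appendix, $\gamma_l\to\infty$ and there is a profile $S_\infty$ with $S_\infty-S_l=O(y^{\gamma_l})$ for all $l$. By (\ref{eqchange}), $\gamma(S_\infty)\ge\gamma_l$ for all $l$. Thus $\gamma(S_\infty)=\infty$, and $\tilde W=S_\infty$ is a barrier.

\medskip\noindent\emph{Step 3: the process stalls.}
Put $\tilde S=S_{l+1}$ and $\gamma=\gamma_l=\gamma(\tilde S)$, and compute the costs with $\tilde S$. Condition (H1) still holds, because each $c_j$ has changed by $O(y^{\kappa-\alpha_0})=o(y^\beta)$. By (\ref{eqtight}) and (\ref{eqsize}),
\begin{equation}\label{eqlow}
c(A_\pm)^+=o(y^{\gamma-\alpha_0}).
\end{equation}
This is $o(y^\beta)$, so $X\to0$ along $A_\pm=(\zeta_\pm,v_\pm)$. The Weierstrass preparation theorem gives
$$c_0=y^{\beta-i\alpha}\,U\prod_{h=1}^i(x-x_h(y)),$$
where $U\asymp1$ on $H$, $i$ is even, and the $x_h=\xi+o(y^\alpha)$ are complex Puiseux series. Define
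$$\alpha^*=\min\{\ord(\zeta_--\zeta_+),\ \ord(x_h-\zeta_+):1\le h\le i\}\in(\alpha,\infty],$$
$$\Delta=|x-\zeta_+|+y^{\alpha^*},\qquad\Lambda=y^{\beta-i\alpha}\Delta^i,\qquad\kappa^*=\beta-i\alpha+(i+1)\alpha^*,$$
with $y^\infty=0$. On $H$ we have $\Delta\le Cy^\alpha$, $\Lambda\Delta\ge y^{\kappa^*}$ and $|c_0|\le C\Lambda$. We also have $c_0\ge\Lambda/C$ where $|x-\zeta_+|\ge Cy^{\alpha^*}$. For any arc $A$ in $H$, the crossing cost of $A_+,A_-,A$ is therefore $\Gamma=O(\Lambda\Delta)$, with $\Lambda\Delta$ evaluated along $A$.

Let $\eta_0=(\alpha-\alpha_0)/3$. We observe that
\begin{equation}\label{eqforbid}
\hbox{no arc in $H$ satisfies both }\ c\le-y^{\eta_0}\Lambda\ \hbox{ and }\ \Lambda\Delta\ge y^{\gamma+\eta_0}.
\end{equation}
Indeed, along such an arc
$$-\hat c\ge y^{\eta_0+\alpha_0}\Lambda/C\ge y^{-2\eta_0}\Lambda\Delta/C .$$
This dominates both $\Gamma$ and $y^\gamma$, so (\ref{eqtight}) would give a descending triple.

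Next we show that $\kappa^*\le\gamma$. Otherwise choose $\eta\in(0,\eta_0)$ with $\gamma+\eta<\kappa^*$ and $\hat c(A_\pm)^+=o(y^{\gamma+\eta})$. Since $\gamma(\tilde S)=\gamma$, the inequality $\hat c\le-y^{\gamma+\eta}$ holds at points of $H$ with $y$ and $v$ arbitrarily small. Hence it holds along an arc $A=(\zeta,v)$ in $H$. As $A_+,A_-,A$ is not a descending triple, $\Lambda\Delta\ge y^{\gamma+\eta}/C$ along $A$. This forces $y^{\alpha^*}=o(|\zeta-\zeta_+|)$, so $c_0\ge\Lambda/C$ along $A$. Along the arc $(\zeta,2v)$ we then have
$$c=2c(A)-c_0\le-\Lambda/C,$$
contrary to (\ref{eqforbid}).

Thus $\alpha^*<\infty$ and $\Lambda\Delta\ge y^\gamma$ on $H$. By (\ref{eqforbid}) and curve selection, there is $\gep>0$ such that $c\ge-y^{\eta_0}\Lambda$ on $H$ for $|v|\le2\gep$ and small $y$. Hence
\begin{equation}\label{eqdom}
2\gep|c_j|\le c_0+y^{\eta_0}\Lambda\quad(j\ge2),\qquad 2c\ge c_0-y^{\eta_0}\Lambda\quad(|v|\le\gep).
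\end{equation}
In the variable $X^*=(x-\zeta_+)/y^{\alpha^*}$ it follows that
$$c_j=y^{\beta^*}(E_j^*(X^*)+o(1)),\qquad\beta^*=\kappa^*-\alpha^*,$$
where $E_0^*\ge0$ has degree $i$ and $2\gep|E_j^*|\le E_0^*$ on $\R$ for $j\ge2$. Around the real zeros $X_g^*$ of $E_0^*$, take disjoint horns $H_g=\{|X^*-X_g^*|\le\delta^*\}$. The profile $\tilde S$ is adapted to each of them, condition (H2) being the inequality $\gamma\ge\kappa^*$.

The multiplicities are smaller than $i$. To see this, note that $\gamma-\alpha_0>\beta^*$. So (\ref{eqlow}) shows that $X^*$ tends to a zero of $E_0^*$ along each of $A_\pm$. Along $A_+$ we have $X^*=0$. A zero of order $i$ would be the only complex zero of $E_0^*$, hence equal to $0$. Then $\zeta_--\zeta_+$ and all the $x_h-\zeta_+$ would have order larger than $\alpha^*$, against its definition.

By induction there are barriers on the $H_g$, equal to $\tilde S$ near their lateral boundaries and to $\tilde S+O(y^{\kappa^*})$ inside. On the rest of $H$ we have $c_0\ge\Lambda/C$, so $c>0$ by (\ref{eqdom}). Extending these barriers by $\tilde S$, we obtain $\tilde W$. Note that $\kappa^*>\kappa$, and that $X\to0$ uniformly on the $H_g$.

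\medskip\noindent\emph{Step 4: cutting off.}
Let $D=\tilde W-S$. In every case, for $\delta/2\le|X|\le\delta$ the function $D$ is independent of $x$, and $|D|+|D_t|+y|D_y|=O(y^\kappa)$. Set $W=S+\varphi(X)D$. Only this range of $X$ needs to be checked.

There $W_x=O(y^\beta)$ and $W_y=O(1+y^\beta|\xi'|)=O(1)$, because $\beta\ge k\alpha_0$. With $c$ and $a$ computed for $S$,
$$\cH W=c-\varphi\,(D_t+aD_y)-\varphi'D\Big(\frac{u-\xi'a}{y^\alpha}-\alpha X\frac ay\Big)+O(y^\kappa).$$
By (\ref{eqsize}), $y^{\kappa-1}a=o(y^\beta)$. By (H1) and (\ref{eqtrack}) we conclude that
$$\cH W\ge y^\beta\big(E_0(X)-C(|u|+|v|)-o(1)\big),$$
which is positive for small $y,u,v$.
\end{proof}

\subsection{A full neighborhood of the origin}

From now on $X=x/y^{\alpha_0}$. For the profile $S=\mu y^{\kappa_0}/\kappa_0$ and bounded $X$, (\ref{eqlead}) gives
\begin{equation}\label{eqroot}
a_j=y^{k\alpha_0}\big(\lambda_jX^k+O(y^{\alpha_0})\big),\qquad c_j=y^{d\alpha_0}\big(R_j(X)+O(y^{\alpha_0})\big),
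\end{equation}
where $R_j(X)=P_j(X,1)-\mu\lambda_jX^k$. Given $X_0\in\R$, let $k'$ be the order of vanishing of $X^k$ at $X_0$. Thus $k'=k$ if $X_0=0$, and $k'=0$ otherwise. The letter $\eta$ denotes a sufficiently small positive rational number. In describing an arc we list only the nonzero components of $v$.

\begin{lem}\label{lemroot}
We have $d\ge1$. There are a function $W_0(x,y)$, smooth off the origin and homogeneous of weighted degree $d+1$, and finitely many curves $X=X_0$ on the two sides of $y=0$, called \emph{valleys}, with the following properties.
\begin{itemize}
\item[(a)] $\cH W_0=Q+O\big((|u|+|v|)\rho^d+\rho^{d+1}\big)$, where $Q(x,y)$ is continuous, homogeneous of weighted degree $d$, and positive off the valleys and the origin.
\item[(b)] Near each valley, $W_0$ is a profile $\mu y^{\kappa_0}/\kappa_0$. The polynomial $R_0$ is positive in a punctured neighborhood of $X_0$. If $i$ is its order at $X_0$, then every $R_j$ has order at least $i$ there.
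\end{itemize}
In Case I the valleys are the two halves of the $y$-axis.
\end{lem}
\begin{proof}
\emph{Case I.} Here $d\ge k\ge1$. Let $i$ be the least power of $x$ occurring in the $P_j$, and let $\sigma_jx^iy^l$ be the corresponding monomials. Take $S=0$ and arcs $X=\tilde Xy^\eta$ with constant $\tilde X\ne0$. Such an arc is forward or backward according to the sign of $\tilde X$. Along it $\omega\sim|\tilde X|^ky^{-\alpha_0+k\eta}$. The crossing cost of two such arcs is $O(y^{\kappa_0+(i+1)\eta})$.

Suppose that $\sigma_0=0$, and choose $j$ with $\sigma_j\ne0$. Take $\tilde X=\pm1$ and $|v_j|=y^{\eta/2}$, with signs such that $v_j\sigma_j\tilde X^i<0$. Then $\hat c\asymp-y^{\kappa_0+(i-k+1/2)\eta}$ on both arcs, and we have a descending triple. Hence $\sigma_0\ne0$, and $i\ne k$ by (\ref{eqalt}).

With $v=0$ we now get
$$y^{-\gamma}\hat c\to\sigma_0\tilde X^i/|\tilde X|^k,\qquad\gamma=\kappa_0+(i-k)\eta .$$
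Here $\gamma\ge1$, since $i<k$ implies $l\ge1$ and so $\kappa_0>1$. If $i$ is odd, or if $i$ is even and $\sigma_0<0$, we can choose $\tilde X_+>0>\tilde X_-$ so that Lemma \ref{lempair} applies. Thus $i$ is even and $\sigma_0>0$. The same conclusion on the side $y<0$ shows that $l$ is even.

The polynomials $P_0(\pm1,Y)$ have leading term $\sigma_0Y^l$. So they are positive for large $|Y|$ and have integral $+\infty$. Hence there are $w_\pm\in C_c^\infty(\R)$ with $\pm w_\pm'<P_0(\pm1,\cdot)$ on $\R$. Put
$$W_0=|x|^{d+1}w_\pm(y/|x|^{k+1})\qquad\hbox{for }\pm x>0,$$
and $W_0=0$ on the $y$-axis. Then (a) holds with $Q=P_0-x^k\partial_yW_0$, and (b) holds with $\mu=0$.

\medskip\noindent\emph{Case II.} Take $S=0$. No arc has $\hat c\asymp-y^\gamma$ with $\gamma<\kappa_0$. Indeed, it would form a descending triple with the arcs $X=1$, $v_2=\pm y^\eta$, because these have $\hat c=O(y^{\kappa_0-\eta})$ and all crossing costs are $O(y^{\kappa_0})$.

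We apply this remark to arcs with $v_2=0$, along which $\omega\asymp1$. Constant $X$ and $v=0$ give $P_0(X,1)\ge0$. Fix $X_0$, and let $i\le\infty$ be the order of $P_0(\cdot,1)$ at $X_0$. The arcs $X=X_0+y^\eta$, $v_j=\pm y^{\eta/2}$ show that $P_j(\cdot,1)$ has order at least $i$ at $X_0$ for $j\ge3$.

Now choose $\mu$ so that the order $l$ of $R_2$ at $X_0$ is different from $k'$, and use the profile $\mu y^{\kappa_0}/\kappa_0$. Suppose that $l<i$. For each $\tilde X>0$, the arcs $X=X_0+\tilde Xy^\eta$, $v_2=\pm y^{\eta/2}$ are one forward and one backward. Along both,
$$yc/a\sim\sigma\tilde X^{l-k'}y^\gamma,\qquad\gamma=\kappa_0+(l-k')\eta,$$
where $\sigma\ne0$ does not depend on $\tilde X$. Again $\gamma\ge1$, since $l<k'$ implies $d>k$. The crossing costs are $O(y^{\kappa_0+(l+2)\eta})$. Now $\hat c\sim yc/a$ on forward arcs, and $\hat c\sim-yc/a$ on backward arcs. As $\tilde X^{l-k'}$ is not constant, Lemma \ref{lempair} applies for two suitable values of $\tilde X$. This contradiction proves that $l\ge i$.

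If $P_0\equiv0$, we conclude that $P_j\equiv0$ for $j\ge3$ and that $P_2(X,1)=\mu X^k$. By (\ref{eqalt}) all the $P_j$ would vanish, which is impossible. So $P_0(1,0)\ne0$ and $d\ge k+1$. Using both sides, we see that $P_0\ge0$ and that its zeros form finitely many valleys. Let $W_0$ be any smooth homogeneous function that equals the profile just found near each valley. Since $a=O(|v|\rho^k+\rho^{k+1})$, (a) holds with $Q=P_0$.
\end{proof}

\begin{thm}\label{teobar}
If a nondegenerate system has no descending triple, then it has a barrier $W$ on a full punctured neighborhood of the origin of $\R^2$. Every trajectory from $0$ with small controls satisfies $z\ge W(t,x,y)$ for small $t$, where $W(t,0,0)=0$. In particular the system is not STLC.
\end{thm}
\begin{proof}
By Lemma \ref{lemroot}(a), $W_0$ is a barrier outside arbitrarily thin sectors around the valleys. It suffices to modify it in the interior of each sector $\Sigma=\{|X-X_0|\le\delta\}$, where it equals a profile $S$. For small $\delta$ and $v$, Lemma \ref{lemroot}(b) and (\ref{eqroot}) give on $\Sigma$
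\begin{equation}\label{eqsector}
c\ge y^{d\alpha_0}|X-X_0|^i/C-Cy^{\kappa_0},\qquad|a|\le Cy^{k\alpha_0}|X-X_0|^{k'}+Cy .
\end{equation}

Suppose that $i\le k'$, and put $W=S-Mt\,\varphi(X-X_0)y^{\kappa_0}$. For $Mt\le1$,
$$\cH W\ge c+M\varphi y^{\kappa_0}-CMt\big(y^{d\alpha_0}|X-X_0|^{k'}+y^{\kappa_0}\big).$$
By (\ref{eqsector}) this is nonnegative if $M$ is large and $t,y$ are small.

Suppose that $i>k'$. In Case I consider the arcs $X=\pm y^\eta$, $v=0$. In Case II consider the arcs $X=X_0+y^\eta$, $v_2=\pm y^{\eta/2}$. One is forward and the other is backward. Along both, $c=O(y^{d\alpha_0+i\eta})$ and $\omega\ge y^{-\alpha_0+(k'+1/2)\eta}/C$. Therefore $\hat c=O(y^{\kappa_0+\eta/2})$ along both.

By (\ref{eqsector}), the points of $\Sigma$ where $c\le0$ satisfy $|X-X_0|\le Cy^{\alpha_0/i}\le y^\eta$. Crossing costs in the range $|X-X_0|\le y^\eta$ are $O(y^{\kappa_0+(i+1)\eta})$. An arc in $\Sigma$ with $\hat c\le-y^{\kappa_0+\eta/4}$ would thus complete a descending triple. By curve selection,
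$$\hat c\ge-y^{\kappa_0+\eta/4}\qquad\hbox{on $\Sigma$, for small $y$ and $v$.}$$
Let $\eta'=\eta/(4i+4)$. Then $S$ is adapted to the horn $\{|X-X_0|\le y^{\eta'}\}$, with $\beta=d\alpha_0+i\eta'$ and $\kappa=\kappa_0+\eta/4$. On the rest of $\Sigma$ we have $c>0$ by (\ref{eqsector}). Proposition \ref{prophorn} provides the required modification.

We have obtained a barrier $W$, and its extension by $0$ at the origin is Lipschitz. Along a trajectory from $0$, let $Z(t)=z-W(t,x,y)$. At almost every time with $(x,y)\ne0$,
$$\dot Z=\cH W+O(|Z|)\ge-C|Z| .$$
At almost every time with $(x,y)=0$, the function $W(t,x(t),y(t))$ has zero derivative. There $\dot Z=b(0,0,z,v)=O(|Z|)$, because $d\ge1$. Since $Z(0)=0$, we get $Z\ge0$. So no point $(0,0,z)$ with $z<0$ is reached in small time with small controls.
\end{proof}

\subsection{The characterization}

\begin{thm}\label{teomain}
Let $f_0,\dots,f_m$ be real analytic vector fields near $0\in\R^3$, with $f_0(0)=0$. The following properties of (\ref{eqsys}) are equivalent.
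\begin{itemize}
\item[(i)] The system is STLC.
\item[(ii)] The origin is STLA.
\item[(iii)] The system is nondegenerate and has both a descending and an ascending triple.
\item[(iv)] Property $(P_\theta)$ holds for some $\theta>0$.
\item[(v)] There are $N$ and $\theta>0$ such that $(P_\theta)$ holds for every system with locally Lipschitz fields $g_j=f_j+O(|q|^N)$, $0\le j\le m$.
\end{itemize}
\end{thm}
\begin{proof}
Theorem \ref{teobar}, applied also after $z\mapsto-z$, shows that (i) implies (iii). Under (iii), Lemma \ref{lemxy} and Proposition \ref{propsuff} provide the six variations of Lemma \ref{lemvar}, so (v) holds. Clearly (v) implies (iv), and (iv) implies (i) and (ii). Finally, (ii) says that the time reversed system is STLC. That system then satisfies (iv), which is invariant under time reversal.
\end{proof}

\begin{rem}
By (iv), the points reachable within time $t$ with controls bounded by $t$ cover the ball of radius $t^{1/\theta}$, for small $t$. Estimate (\ref{eqhol}) holds with an exponent independent of $\gep$. If the fields are globally Lipschitz, the usual dynamic programming argument \cite[Ch.~IV]{bcd} shows that $T_\gep$ is locally $\theta$-H\"older continuous on the open set where it is finite.
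\end{rem}

\section{Examples}

\begin{exa}(Jakubczyk's system, see \cite{su1}.)
Let $\dot x=u$, $\dot y=x$, $\dot z=y^2+x^3$. This is Case I with $k=1$. Take $S=0$ and the arcs $x=y^{3/5}$ and $x=-2y^{3/5}$. Then $y^{-11/5}\hat c$ tends to $1$ and $-4$ respectively, while $\Gamma=O(y^{12/5})$. Lemma \ref{lempair} gives a descending triple. The arcs $x=2y^{3/5}$ and $x=-y^{3/5}$ give an ascending one. We recover the known fact that the system is STLC.
\end{exa}

\begin{exa}(The crossing cost decides.)
For an integer $p\ge1$, let
$$\dot x=u,\qquad\dot y=v,\qquad\dot z=(x^2-y^4)^2+y^p(3xy^4-x^3)\,v .$$
This is Case II with $k=0$. With $S=0$, the arcs $x=\mp y^2$, $v=\pm y^{1/2}$ both have $\hat c\sim-2y^{p+7}$, and $\Gamma=2y^{10}$. For $p\le2$ they give a descending triple, and exchanging the two curves gives an ascending one.

For $p\ge3$, take $W=y^{p+7}w(x/y^2)$, where $w\in C_c^\infty(\R)$ equals $\pm2/(p+7)$ near $\pm1$. Near the origin, both $|W_x|$ and $|y^p(3xy^4-x^3)-W_y|$ are bounded by $C(x^2-y^4)^2$. So $W$ is a barrier. The system is therefore STLC if and only if $p\le2$.
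\end{exa}

\begin{exa}\label{exasmooth}(Analyticity is needed.)
Let $\dot x=u$, $\dot y=v$, $\dot z=x^2-h(y)$. Brackets of length at most three span $\R^3$ at the origin for each $h$ below. The system is STLC for $h=y^{2p}$, $p\ge2$, and is not STLC for $h=0$. So the order $N$ in Theorem \ref{teomain} cannot be bounded in terms of the rank condition.

For $h=e^{-1/y^2}$ the system is smooth and STLC, since excursions along the two axes move $z$ in opposite directions. However, $z\ge-te^{-1/t^2}$ at time $t$ when $|v|\le1$, and none of its Taylor approximations is STLC. Both (iv) and (v) fail.
\end{exa}

\begin{exa}\label{exanonaff}(The affine structure is needed.)
Let
$$\dot x=u,\qquad\dot y=v,\qquad\dot z=(yu+xv)^2-xy^2u,$$
and put $w=xy$. Fix small $r,\gep>0$ and let $0<M<r^2$. Consider the planar loop through
$$(0,0),\quad(0,r),\quad(M/r,r),\quad(r,M/r),\quad(r,0),\quad(0,0).$$
Its third side lies on the hyperbola $w=M$, and the other sides are straight. Run the two short sides at constant speed in time $r/\gep$ each, and the others with speed $\gep$. Then $z$ changes by at most
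$$2\gep M^2/r-M^2\log(r^2/M),$$
which is negative for small $M$. The reversed loop raises $z$. Both changes depend continuously on $M$ and tend to $0$ with it. Since $r$ is arbitrary and $x,y$ are directly controlled, the system is STLC.

Now take any trajectory from $0$ with $|u|,|v|\le2$ that returns to $x=y=0$ at a small time $t$, and let $M=\max|w|$. Differentiating $w^2\log|x|$ and using $|w|\le|x|$, we get
$$z(t)=\int_0^t\big(\dot w^2+2w\dot w\log|x|\big)\ge\int_0^t\Big(\frac{\dot w^2}2-2w^2\log^2|w|\Big)\ge2M^2\Big(\frac1t-t\log^2M\Big).$$
A negative value requires $M<e^{-1/t}$, so $z(t)\ge-2e^{-2/t}/t$. No H\"older estimate holds.

The same bound holds if $(yu+xv)^2$ is replaced by $(y,x)B(y,x)^T$, where the symmetric matrix $B$ is a further control subject to $B\ge(u,v)^T(u,v)$ and $\mathrm{tr}\,B\le2$. This is a control affine system in $\R^3$ with a fixed compact convex control set. It is controllable in small time, and its reachable sets contain no ball of radius $t^N$ around the origin for small $t$.
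\end{exa}

\section{Appendix: convergence of the corrections}

We use the theorem of Briot and Bouquet \cite[Ch.~11]{hi} in the following form. Let $F$ be analytic near $(0,0)$, with $F(0,0)=0$ and $F_w(0,0)$ not a positive integer. Then the equation $\tau\,dw/d\tau=F(\tau,w)$ has a unique formal power series solution with $w(0)=0$, and this series converges.

\begin{lem}\label{lemconv}
Let $\pi_h(y,z,\gep)$ be finitely many subanalytic functions. Let $S_0$ be a Puiseux series and $S_{l+1}=S_l+\mu_ly^{\gamma_l}$, where $\mu_l\ne0$ and the rational exponents $\gamma_l>1$ increase strictly. Suppose that for each $l$ there is $h$ such that (\ref{eqcenter}) holds. Then $\gamma_l\to\infty$, and there is a Puiseux series $S_\infty$ with $S_\infty-S_l=O(y^{\gamma_l})$ for all $l$.
\end{lem}
\begin{proof}
Call a Puiseux series $\zeta$ a \emph{limit} if $\ord(\zeta-S_l)\ge\gamma_l$ for all $l$. If a limit exists, then $\zeta-S_0$ contains all the terms $\mu_ly^{\gamma_l}$. So $\gamma_l\to\infty$, and we are done. Assume that there is no limit.

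\medskip\noindent\emph{Step 1: the functions $\pi_h$ are analytic along the sequence.}
Let $\zeta_g(y,\gep)$ be the centers of all the $\pi_h$ in the variable $z$. By (S2), their Puiseux coefficients in $y$ are analytic on a common interval $0<\gep<\gep_0$.

Suppose that some $g$ satisfies, for every $l$, the inequality $\ord(\zeta_g-S_l)\ge\gamma_l$ for all small $\gep$. By analytic continuation of the coefficients, these inequalities hold on the whole interval. Then $\zeta_g(\cdot,\gep_0/2)$ is a limit, which we have excluded.

An inequality $\ord(\zeta_g-S_l)<\gamma_l$ persists when $l$ increases. So, after reducing $\gep_0$, there are $l_0$ and a rational $\sigma$ with
$$\ord(\zeta_g-S_{l_0})<\sigma<\gamma_{l_0}\qquad\hbox{for all $g$ and }0<\gep<\gep_0 .$$
For $z=S_{l_0}+y^\sigma w$ with $w$ bounded, we have
$$z-\zeta_g=(S_{l_0}-\zeta_g)\Big(1+\frac{y^\sigma w}{S_{l_0}-\zeta_g}\Big),$$
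and the last fraction tends to $0$ with $y$. For each $\pi_h$, these points therefore lie in a single band of (S3) when $y$ is small.

Apply (S2) to the coefficients $A,B$ of the prepared form, and reduce $\gep_0$ once more. For a suitable $n$ and $\tau=y^{1/n}$, each expression $B|z-\zeta_g|^{r'}$ is a power of $\tau$ times an analytic function of $(\tau,w,\gep)$. The bounded ones are analytic. Hence
\begin{equation}\label{eqanal}
\pi_h(y,S_{l_0}+y^\sigma w,\gep)=\tau^{-\nu}G_h(\tau,w,\gep),
\end{equation}
where $\nu$ is an integer and $G_h$ is analytic near $\{0\}\times\{0\}\times(0,\gep_0)$. We may assume that $\sigma$ and the exponents of $S_{l_0}$ lie in $\frac1n\mathbb Z$.

\medskip\noindent\emph{Step 2: the denominators are bounded.}
Let $l\ge l_0$, and suppose that the exponents of $S_l$ lie in $\frac1n\mathbb Z$. By (\ref{eqanal}), so do those of $S_l'-\pi_h(y,S_l,\gep)$. By (\ref{eqcenter}), $\gamma_l\in\frac1n\mathbb Z$. Inductively this holds for all $l\ge l_0$. Thus $\gamma_l\to\infty$, and $S_l$ tends to a formal series $\hat S$ in $\tau$.

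\medskip\noindent\emph{Step 3: the formal series converges.}
One function $\pi=\pi_h$ satisfies (\ref{eqcenter}) for infinitely many $l$. By (\ref{eqanal}) and Taylor's formula, as formal series,
$$S_l'-\pi(y,S_l,\gep)=\big[\hat S'-\pi(y,\hat S,\gep)\big]-(\hat S-S_l)'+\pi_z(y,\hat S,\gep)(\hat S-S_l)+O(y^{2\gamma_l-C}),$$
with $C$ independent of $l$. All coefficients are analytic in $\gep\in(0,\gep_0)$, and $\hat S-S_l$ has order $\gamma_l$.

Taking $l$ large in (\ref{eqcenter}), we see that each coefficient of the square bracket vanishes for small $\gep$, hence identically. Next, for large $l$ the left side can have order $\gamma_l-1$ only if $\ord\pi_z(y,\hat S,\gep)\ge-1$. This holds for small $\gep$, hence on the whole interval.

Fix $\gep$. For large $l$ put $p=n\gamma_l-1$. The formal series $w=\tau^{-p}(\hat S-S_l)$ vanishes at $\tau=0$ and solves
$$\tau\frac{dw}{d\tau}=F(\tau,w):=n\tau^{n-p}\big[\pi(y,S_l+\tau^pw,\gep)-S_l'\big]-pw .$$
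The Taylor formula above gives $F(\tau,0)=O(\tau)$. The coefficient of $w$ is $ny\,\pi_z(y,S_l,\gep)-p$. It is bounded as $\tau\to0$, and its value at $\tau=0$ is negative for large $l$. By (\ref{eqanal}), the terms of higher degree in $w$ contain only positive powers of $\tau$ when $l$ is large. So $F$ is analytic near $(0,0)$, and the theorem of Briot and Bouquet applies. Thus $\hat S$ converges and is a limit, a contradiction.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ag} A.~A. Agrachev, Is it possible to recognize local controllability in a finite number of differentiations?, in \emph{Open Problems in Mathematical Systems and Control Theory}, Springer, 1999, 15--18.
\bibitem{ag2} A.~A. Agrachev, Newton diagrams and tangent cones to attainable sets, in \emph{Analysis of Controlled Dynamical Systems}, Birkh\"auser, 1991.
\bibitem{agg} A.~A. Agrachev, R.~V. Gamkrelidze, Local controllability and semigroups of diffeomorphisms, \emph{Acta Appl. Math.} 32 (1993), 1--57.
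\bibitem{bcd} M. Bardi, I. Capuzzo-Dolcetta, \emph{Optimal Control and Viscosity Solutions of Hamilton-Jacobi-Bellman Equations}, Birkh\"auser, 1997.
\bibitem{bm1} K. Beauchard, F. Marbach, A unified approach of obstructions to small-time local controllability for scalar-input systems, arXiv:2205.14114.
\bibitem{bm2} K. Beauchard, F. Marbach, Some quartic control results for scalar-input systems, arXiv:2608.28582.
\bibitem{bm3} K. Beauchard, F. Marbach, Factor-parity Hall sets and controllability, arXiv:2609.04056.
\bibitem{cor} J.-M. Coron, \emph{Control and Nonlinearity}, Amer. Math. Soc., 2007.
\bibitem{dm} L. van den Dries, C. Miller, Geometric categories and o-minimal structures, \emph{Duke Math. J.} 84 (1996), 497--540.
\bibitem{fr} H. Frankowska, Local controllability of control systems with feedback, \emph{J. Optim. Theory Appl.} 60 (1989), 277--296.
\bibitem{gh} T. Gherdaoui, Quadratic obstructions to small-time local controllability for multi-input systems, arXiv:2412.17384.
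\bibitem{glmp} L. Giraldi, P. Lissy, C. Moreau, J.-B. Pomet, Necessary conditions for local controllability of a particular class of systems with two scalar controls, arXiv:1907.04706.
\bibitem{gs} D.~Yu. Grigoriev, M.~F. Singer, Solving ordinary differential equations in terms of series with real exponents, \emph{Trans. Amer. Math. Soc.} 327 (1991), 329--351.
\bibitem{hi} E. Hille, \emph{Ordinary Differential Equations in the Complex Domain}, Wiley, 1976.
\bibitem{ja} S. Jafarpour, On small-time local controllability, \emph{SIAM J. Control Optim.} 58 (2020), 425--446.
\bibitem{ka} M. Kawski, Control variations with an increasing number of switchings, \emph{Bull. Amer. Math. Soc.} 18 (1988), 149--152.
\bibitem{lr} J.-M. Lion, J.-P. Rolin, Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles, \emph{Ann. Inst. Fourier} 47 (1997), 859--884.
\bibitem{mar} F. Marbach, \emph{Small-time local controllability of nonlinear ODEs}, Habilitation thesis, Universit\'e PSL, 2026, arXiv:2612.49070.
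\bibitem{par} A. Parusi\'nski, Lipschitz stratification of subanalytic sets, \emph{Ann. Sci. \'Ecole Norm. Sup.} 27 (1994), 661--696.
\bibitem{paw} W. Paw\l ucki, Le th\'eor\`eme de Puiseux pour une application sous-analytique, \emph{Bull. Polish Acad. Sci. Math.} 32 (1984), 555--560.
\bibitem{pe} N.~N. Petrov, Local controllability, \emph{Differ. Uravn.} 12 (1976), 2214--2222.
\bibitem{so} P. Soravia, A Hamiltonian approach to small time local attainability of manifolds for nonlinear control systems, arXiv:2208.13476.
\bibitem{ste} G. Stefani, On the local controllability of a scalar-input control system, in \emph{Theory and Applications of Nonlinear Control Systems}, North-Holland, 1986, 167--179.
\bibitem{su1} H.~J. Sussmann, Lie brackets and local controllability: a sufficient condition for scalar-input systems, \emph{SIAM J. Control Optim.} 21 (1983), 686--713.
\bibitem{su2} H.~J. Sussmann, A general theorem on local controllability, \emph{SIAM J. Control Optim.} 25 (1987), 158--194.
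\end{thebibliography}

\end{document}
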